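\documentclass[12pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\allowdisplaybreaks

\begin{document}

\begin{center}\Large\bf
The planar $\Phi^3_6$ matrix QFT model is reflection positive\\
and has non-trivial scattering
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We construct the translation invariant large-$\mathcal N$
$\Phi^3$ matrix field theory on $\R^6$, for small real coupling, as the
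continuum limit of its planar lattice series. The model is just
renormalisable and asymptotically free. We prove that the Schwinger
functions of all orders are Euclidean invariant, clustering and
reflection positive. They define a Poincar\'e covariant quantum theory
with positive metric, unique vacuum and a sharp isolated mass shell.
Locality holds in the form appropriate to $\mathcal N=\infty$: a left
and a right field commute at spacelike separation. The two-particle
Haag--Ruelle scattering is non-trivial.
\end{abstract}

\section{Introduction}

When the size $\mathcal N$ of a matrix field tends to infinity, only
planar graphs survive \cite{tH74}, and their number grows only
exponentially \cite{Tutte,BIPZ}. The cubic model has the formal action
\begin{equation}
S[\Phi]=\mathcal N\int_{\R^D}dx\,\mathrm{Tr}\Big(\frac12\Phi(-\Delta+M^2)\Phi
-\frac g3\Phi^3\Big),\label{action}
\end{equation}
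where $\Phi(x)$ is Hermitean and traceless. For real $g$ there is no
functional integral, but the planar sum can still converge. In $D=6$ the
cubic interaction is just renormalisable and perturbatively
asymptotically free \cite{MW}. The question is whether the planar sum is
a relativistic quantum theory in which particles interact.

Grosse and Steinacker \cite{GS} and Grosse, Sako and Wulkenhaar
\cite{GSW} solved a variant that comes from Moyal space with a harmonic
potential. In terms of variables $u\in\R^6$ attached to the faces of a
graph, their lines carry the weight $(|u|^2+|u'|^2+1)^{-1}$, while those
of (\ref{action}) carry $(|u-u'|^2+1)^{-1}$. It is shown in \cite{GSW}
that the two-point function of the variant is reflection positive in
$D=4,6$. Two questions are left open there: reflection positivity of the
higher functions, and whether the continuous spectrum describes
scattering. The Schwinger functions of \cite{GSW} do not cluster and
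their mass shell has non-zero width, so the usual scattering theory does
not apply to them.

For translation invariant planar models the closest results are those of
't~Hooft \cite{tH83} and Rivasseau \cite{Riv}; see also \cite{PS}. They
construct the Euclidean functions of the planar $\Phi^4_4$ model with the
wrong sign of the coupling and prove Borel summability. Truncated
skeleton equations for $\Phi^3_6$ are studied in \cite{CM}. We know of
no published proof of reflection positivity to all orders, or of
scattering, for a just renormalisable interacting planar model.

The present paper answers both questions of \cite{GSW} for the model
(\ref{action}) itself, in six dimensions. Let $\theta$ be the
automorphism induced by time reflection. The involution $*$ reverses the
order of factors. Units and the renormalised coupling $\lambda$ are fixed
by the normalisation conditions (\ref{norm}) below.

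\begin{thm}\label{main}
There is $\lambda_0>0$ such that the following holds for
$0<\lambda<\lambda_0$. For every small bare coupling $g>0$ one can choose
the bare mass so that the planar lattice series converges and has
renormalised coupling $\lambda$. As $g\to0$, the lattice spacing tends to
zero and the renormalised Schwinger functions converge to tempered
distributions $S_N$ on $\R^{6N}$ with these properties.
\begin{enumerate}
\item[(i)] The $S_N$ are Euclidean invariant. They are the moments of
bounded self-adjoint operators $\Phi(f)$ in a tracial state $\tau$, and
\[
\tau\big((\theta A)^*A\big)\ge0
\]
for every polynomial $A$ in the fields at positive times.
\item[(ii)] They continue to the Wightman functions of two Hermitean
scalar fields $\varphi_\sL,\varphi_\sR$ on a Hilbert space. The theory is
Poincar\'e covariant, with positive energy, a unique vacuum $\Omega$ and
a mass gap. We have $\varphi_\sL(x)\Omega=\varphi_\sR(x)\Omega$, and
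$[\varphi_\sL(x),\varphi_\sR(y)]=0$ for spacelike $x-y$.
\item[(iii)] The K\"all\'en--Lehmann measure consists of an atom at a mass
$m=1+O(\lambda^2)$ and a part supported on masses $\ge 8/5$. The squared
running coupling at scale $s\to\infty$ is asymptotic to $64\pi^3/\log s$,
and the propagator is $p^{-2}(\log|p|)^{1/3+o(1)}$.
\item[(iv)] Two-particle incoming and outgoing Haag--Ruelle states exist,
and there are wave packets for which they differ.
\end{enumerate}
\end{thm}

The theorem concerns $\mathcal N=\infty$, and we do not claim that
$\varphi_\sL$ commutes with itself at spacelike separation. That fails
already for $\lambda=0$, where the fields act on the unsymmetrised Fock
space \cite{Green,CL}. The result is therefore not a Wightman theory in
the strict sense. It also makes no statement on the higher functions of
the harmonic variant.

The proof rests on the fact that, for real $g$, every bare graph is
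non-negative in position space. In secs.~\ref{sec:sd} and \ref{sec:lim}
we show that the \emph{bare} series converges all the way to the
continuum limit. We combine 't~Hooft's use of skeleton equations
\cite{tH83}, multiscale power counting \cite{FMRS}, and a continuity
argument in the style of \cite{BFS}. In sec.~\ref{sec:rp} we show that
convergence of the bare series implies reflection positivity. The tool is
stochastic quantisation \cite{PW} with free noise \cite{Doug,BS,GSh},
which turns the series into a sum of non-negative vectors in Fock space.
Sec.~\ref{sec:scat} extracts the scattering amplitude from Euclidean
estimates.

\section{The setup}

\subsection{Planar Schwinger functions}

Let $g>0$, $0<M^2\le1$ and $E=-\Delta+M^2$ on $\Z^6$. A \emph{graph with
$N$ legs} is drawn in a disc, with $N$ univalent vertices on the boundary
and $n$ trivalent vertices inside. Every component must reach the
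boundary. Tadpoles are excluded: no line may cut off a component without
legs. On polynomials in non-commuting self-adjoint letters $\Phi(x)$ we
define $\tau(1)=1$ and
\begin{equation}
\tau(\Phi(x_1)\cdots\Phi(x_N))=\sum_{\text{graphs}}g^n
\sum_{y_1,\dots,y_n\in\Z^6}\ \prod_{\text{lines }(y,y')}E^{-1}(y,y').
\label{tau}
\end{equation}
Order by order this is the limit of
$\mathcal N^{-1}\langle\mathrm{Tr}\,\Phi(x_1)\cdots\Phi(x_N)\rangle$ for
the lattice version of (\ref{action}); tracelessness removes the
tadpoles. We take (\ref{tau}) as the definition. It is invariant under
cyclic permutation and reversal of the word, and it is a sum over
non-crossing partitions of products of connected functions $S^c_N$.
There are at most $C^{n+N}$ graphs \cite{Tutte}.

The line at a leg ends at another leg or at a vertex. For every word $A$
this gives the identity of formal power series
\begin{equation}
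\tau\big(A\,(E\Phi)(x)\big)=\sum_{A=A_1\Phi(x)A_2}\tau(A_1)\tau(A_2)
+g\,\tau\big(A\,[\Phi(x)^2-\tau(\Phi(x)^2)]\big).\label{SD}
\end{equation}
The random walk expansion of $E^{-1}$ shows:
\begin{itemize}\itemsep0pt
\item $E^{-1}(x,y)$ is a power series in $1-M^2$ with non-negative
coefficients;
\item increasing $M^2$ multiplies $E^{-1}(x,y)$ by at most
$e^{-\delta|x-y|}$, for some $\delta>0$.
\end{itemize}

\subsection{Normalisation and face variables}

We pass to the field $Z^{-1/2}a^{-2}\Phi(x/a)$ on $a\Z^6$. Its bare
coupling is $g_0=gZ^{3/2}$. In momentum space let $G$ be the two-point
function. Let $\Sigma$, $\Gamma$, $\Gamma_N$ be the one-particle
irreducible (1PI) functions with two, three and $N\ge4$ legs. Then
\[
W:=1/G=Z(\hat p^2+M^2/a^2)-\Sigma,\qquad
\hat p^2=2a^{-2}\sum\nolimits_\mu(1-\cos ap_\mu).
\]
We fix $a$, $Z$ and define the renormalised coupling by
\begin{equation}
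W(0)=1,\qquad\partial_\mu\partial_\nu W(0)=2\delta_{\mu\nu},\qquad
\lambda_r=\Gamma(0).\label{norm}
\end{equation}
If $\Sigma_0(x)\ge0$ is the self-energy before rescaling, then
$Z^{-1}=1+\frac1{12}\sum_x|x|^2\Sigma_0(x)$ and
$a^2=Z(M^2-\sum_x\Sigma_0(x))$. Hence $a$ and $Z$ increase with $M^2$,
and $a\le M\le1$.

Momenta are complex, with real part in the torus $\R^6/(2\pi/a)\Z^6$. Put
\[
\jp p=1+|\mathrm{Re}\,p|\le\Lambda:=1+\pi\sqrt6/a,\qquad W_0=1+\hat p^2,
\qquad G_0=1/W_0 .
\]
For $|\im p|\le4/5$ we have $\mathrm{Re}\,W_0\ge c\jp p^2$, because
$2(\cosh\frac45-1)<1$.

We attach a momentum label to each face of a graph, and a line carries
the difference of the two adjacent labels. Inner labels are real and are
integrated with $d^6u/(2\pi)^6$. The outer labels $u_1,\dots,u_N$ give
the leg momenta $p_i=u_i-u_{i+1}$. They are \emph{admissible} if
$|\im u_i|\le4/5$. In a 1PI graph a line borders at most one outer face.
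So with admissible labels every internal line has $|\im k|\le4/5$, and
every vertex has admissible labels. We consider $G$ for $|\im p|\le4/5$,
and $\Sigma,W$ for $|\im p|\le8/5$. For a triple of momenta we write
\[
P=\max_i\jp{p_i},\qquad q=\min_i\jp{p_i},\qquad Q=P^{3/5}q^{2/5},
\]
and $P_v,Q_v$ for these quantities at a vertex $v$. The two larger
members of a triple are at least $P/2$.

We call $M^2$ \emph{subcritical} if the series for $G$ and $\Gamma$
converge at imaginary arguments in these domains, and still do so when
$M^2$ is slightly decreased at fixed $a,Z$. By the random walk facts this
is an open condition. Under it $G,\Gamma,\Sigma$ are smooth on the closed
domains, and they and their derivatives are continuous in $M^2$.

\section{Schwinger-Dyson equations and running coupling}\label{sec:sd}

\subsection{Equations}

The legs of a subgraph are the half-lines at its vertices that do not
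belong to its lines. A \emph{skeleton} is a 1PI graph with $N\ge3$ legs
and $n\ge3$ vertices in which every connected proper subgraph containing
a line has at least four legs. Its amplitude $A_T$ is formed with $G$ on
the lines and $\Gamma$ at the vertices. The usual skeleton expansion
reads
\begin{equation}
\Gamma=g_0+V,\quad V=\sum_{T:\,N=3}A_T,\qquad
\Gamma_N=\sum_{T:\,N\text{ legs}}A_T\quad(N\ge4).\label{skel}
\end{equation}
Each 1PI graph is counted once. Indeed, after the self-energy insertions
are removed the dual graph is simple, and two triangles in a simple plane
graph do not cross. The rearrangement is legitimate because all terms are
non-negative in position space.

Fix $u_1,u_2$, and write $\Gamma(u)=\Gamma(u_1,u_2,u)$ and
$D(u)=G(u_1-u)G(u-u_2)$. In a three-leg skeleton $T$, let $v_i$ be the
vertex at the leg $p_i$, and let $T'$ be $T$ without $v_1$ and its two
lines. Summing the amplitudes of the $T'$ gives a kernel $K$ with
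\begin{equation}
V(u)=\int K(u,u')D(u')\Gamma(u')\,du',\qquad\Sigma=g_0\int D\Gamma .
\label{BS}
\end{equation}
The kernel is symmetric. To see this, join the three legs at a new vertex
$v_\infty$. The skeleton condition then says that every cut of at most
three lines isolates a single vertex. This condition is invariant under
the reflection that exchanges $v_1$ with $v_\infty$ and $u$ with $u'$.

Let $\delta$ be a derivative in $u_1$ and put $Y=D\Gamma$. Using
$g_0=\Gamma-KY$ and $\delta\Gamma=(\delta K)Y+K\delta Y$, we get
\begin{equation}
\delta\Sigma=\int\Gamma^2\,\delta D+\iint Y\,(\delta K)\,Y.\label{ward}
\end{equation}
This is Ward's way \cite{Ward} of removing the overlapping divergences
and the bare coupling from the self-energy.

For $1\le s\le\Lambda$ let $p_s=\frac{s-1}{10}e$, where $e$ is a lattice
direction. Define
\[
z(s)=\frac{W(p_s)}{W_0(p_s)},\qquad
\gamma(s)=\Gamma\big|_{(p_s,p_s,-2p_s)},\qquad
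\alpha(s)=\frac{\gamma(s)^2}{z(s)^3}.
\]
Thus $z(1)=1$ and $\alpha(1)=\lambda_r^2$.

\begin{defn}
A subcritical theory is \emph{regular} if $z,\gamma>0$,
$\alpha\le\alpha_1$, and
\begin{align}
|\partial^dW(p)-z(\jp p)\partial^dW_0(p)|&\le\varepsilon\,z(\jp p)\jp p^{2-d}
&&(0\le d\le3),\label{B1}\\
|\Gamma-\gamma(P)|\le\varepsilon\gamma(P),\quad
|\partial^d\Gamma|&\le\varepsilon\gamma(P)Q^{-d}&&(1\le d\le3).\label{B2}
\end{align}
\end{defn}

We put $\kappa=1/400$, then choose $\varepsilon$ small, and then
$\alpha_1$ small. Constants $C$ do not depend on $a,g,\varepsilon,\alpha_1$.
In a regular theory $|\partial^dG(p)|\le Cz(\jp p)^{-1}\jp p^{-2-d}$.
Differentiating along the ray $p_s$ gives
$|sz'/z|+|s\gamma'/\gamma|\le C\varepsilon$. So $z,\gamma,\alpha$ are
\emph{slowly varying}: their values at two scales differ by at most the
ratio of the scales to the power $C\varepsilon$.

\subsection{Power counting}

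Let $T$ be a skeleton with $n$ vertices and fixed leg momenta. Let $\mu$
and $\nu$ be the smallest and the largest $\jp{k_l}$ among its lines. Let
$r_v$ be the ratio of the largest to the smallest $\jp{k_l}$ among the
internal lines at $v$. On the loop momenta put
\[
d\mathfrak m=\prod_l\jp{k_l}^{-2}\prod_vr_v^{1/100}\,dk .
\]

\begin{lem}\label{pc}
(a) If $N\ge4$, then $\int\nu\,d\mathfrak m\le C^n$.

(b) Let $N=3$ and $\jp{p_1}=q$, and let $\mu'$ be the smallest
$\jp{k_l}$ in $T'$. If $0\le\beta\le1$, $\beta_1,\beta_2\ge0$ and
$\beta+\frac1{10}\le\beta_1+\beta_2\le3$, then
\[
\int\nu^\beta\mu^{-\beta_1}\mu'^{-\beta_2}d\mathfrak m\le
C^nP^{\beta-\beta_1-\beta_2}(P/q)^{\max(\beta_1-1.9,\,0)}.
\]
\end{lem}

\begin{proof}
Fix the scales $j_l=\lfloor\log_2\jp{k_l}\rfloor$. For $j\ge1$ let $T_j$
be the subgraph formed by the lines with $j_l\ge j$. Choose a spanning
tree greedily from the highest scale downwards, and use the other lines
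as loop momenta. The volume of the region with these scales is then at
most $C^n\prod_j2^{6\,\mathrm{loops}(T_j)}$. With the propagators we get
\[
C^n\prod_j2^{-\omega_j},\qquad
\omega_j=\sum_{\text{components of }T_j}(2\,\mathrm{legs}-6).
\]
Unless $T_j$ is empty, or $T_j=T$ and $N=3$, each component has at least
four legs, so $\omega_j\ge2$.

Let $b_j$ count the vertices that meet both $T_j$ and an internal line
outside $T_j$. Then $b_j\le2\omega_j$ and
$\prod_vr_v\le2^n\prod_j2^{b_j}$. Moreover $\sum_jb_j$ is the sum over
the vertices of the spread of the scales at the vertex. Hence
$\prod_j2^{-b_j/100}$ sums to at most $C^n$ over all assignments with a
given highest scale. Set this factor aside. With $\beta=1$,
$\beta_1=\beta_2=0$ in case (a), level $j$ contributes at most $2^{e_j}$,
where
\[
e_j=-0.96\,\omega_j+\beta\,1_{T_j\ne\emptyset}-\beta_1\,1_{T_j=T}
-\beta_2\,1_{T_j\supset T'} .
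\]
In case (a), $e_j\le-0.92$ up to the highest scale, which proves the
claim.

In case (b) we have $\nu\ge P/2$. A non-empty level with $2^j>P$ has
$e_j\le-1/10$, so the highest scale can be summed.

Consider a level with $2^j<P/(4n)$. The lines outside $T_j$ are too soft
to carry $p_2$ or $p_3$. By momentum conservation one component $X$ of
$T_j$ contains both $v_2$ and $v_3$. Suppose $T_j\ne T$. If $v_1\in X$,
then $X$ has at least five legs, since $T$ is 1PI. If $v_1\notin X$, then
$q\le2n2^j$, and $X$ has at least five legs unless it is attached to the
rest by just two lines. In that last case the rest is connected and has
three legs, so it is $v_1$ alone and $T_j=T'$.

Thus either $T_j=T$, or $\omega_j\ge4$, or $T_j=T'$ and $2^j\ge q/(2n)$.
In the first two cases $e_j\le\beta-\beta_1-\beta_2$. In the third, $e_j$
exceeds this by at most $\beta_1-1.9$. The remaining $O(\log n)$ levels
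cost a power of $n$.
\end{proof}

A \emph{marked} integrand is a product of line factors bounded by
$Cz(\jp k)^{-1}\jp k^{-2}$ and vertex factors bounded by $C\gamma(P_v)$,
where each mark on a line gives an extra $\jp k^{-1}$ and each mark on a
vertex an extra $Q_v^{-1}$. In a regular theory a derivative acts as a
mark. We allow an additional factor $R^\kappa$. Here $R$ is the ratio of
the largest to the smallest of the numbers $\jp{k_l}$ and $P$ (for the
self-energy, $\jp{k_l}$ and $\jp p$).

\begin{lem}\label{marks}
In a regular theory the following bounds hold for the absolute values,
summed over skeletons and positions of the marks.

(a) With $d\in\{1,2,3\}$ marks, $V$ is at most
$C\alpha(P)\gamma(P)Q^{-d}$. The skeletons other than the triangle
contribute at most $C\alpha(P)^2\gamma(P)Q^{-d}$.

(b) Put three marks on the terms of (\ref{ward}), at least one of them on
$D$ in the first term and on $K$ in the second. With $s=\jp p$, the two
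terms are at most $C\alpha(s)z(s)/s$ and $C\alpha(s)^2z(s)/s$.
\end{lem}

\begin{proof}
(a) Write $\gamma=\alpha^{1/2}z^{3/2}$ and assign a factor $z^{-1/2}$ to
each end of a line. By slow variation, a vertex then contributes at most
$C\alpha(P_v)^{1/2}r_v^{C\varepsilon}$, times $z(P_v)^{1/2}$ if it
carries a leg. Move the three factors $z^{1/2}$ and $\min(n,5)$ of the
factors $\alpha^{1/2}$ to the scale $P$, at the cost $R^{C\varepsilon}$.
Bound the other factors $\alpha$ by $\alpha_1$. Since
$R\le2(\nu/P)\prod_vr_v$, what remains is $(\nu/P)^{1/100}d\mathfrak m$
times the marks.

A mark costs at most $\mu^{-3/5}\min(\mu,q)^{-2/5}$, so $d$ marks cost at
most
\[
\mu^{-d}+\mu^{-3d/5}q^{-2d/5}.
\]
Lemma~\ref{pc} bounds the first term by
$C^nP^{-d}(P/q)^{\max(d-1.9,0)}\le C^nQ^{-d}$, and the second by
$C^nQ^{-d}$ because $3d/5\le1.8$. The sum over skeletons converges for
small $\alpha_1$. The triangle is the only skeleton with $n<5$.

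(b) Suppose first that $\jp{p_1}=q$. Every vertex of $T'$ meets a line of
$T'$, so a mark on $T'$ costs at most
\[
C\mu'^{-3/5}\min(\mu,P)^{-2/5}\le C\mu'^{-3/5}\mu^{-2/5}(\nu/P)^{2/5}.
\]
Apply Lemma~\ref{pc} with $\beta=0.41$, $\beta_2=0.6$, and
$\beta_1=0.4+(d-1)$ or $\beta_1=0.4+0.6(d-1)$. If one of the $d$ marks is
on $T'$, the bound in (a) improves to $C\alpha\gamma P^{-1}Q^{1-d}$.

Both terms of (\ref{ward}) are now single integrals over a triple
$(p,k,k')$, where $k,k'$ are the momenta in $D$. Slow variation moves the
weights to the scale $s$ at the cost $(P/q)^{1/10}$. Where $\jp p=q$, the
marks give $P^{-1}Q^{-2}$, and
\[
\int_{\jp k\ge s}d^6k\,\jp k^{-5}\,\jp k^{-6/5}s^{-4/5}(\jp k/s)^{1/10}\le C/s.
\]
Elsewhere we may assume $\jp k=q$. Then $P\le2s$, the marks give at most
$q^{-3}$, and
$\int_{\jp k\le s}d^6k\,s^{-2}\jp k^{-5}(s/\jp k)^{1/10}\le C/s$.
\end{proof}

At fixed $a$ an artificial mark can always be inserted, since
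$1\le\Lambda/\jp k$. So (\ref{BS}) and (\ref{ward}) converge absolutely
and may be differentiated term by term.

\subsection{Asymptotic freedom}

\begin{prop}\label{flow}
In a regular theory, (\ref{B1}) and (\ref{B2}) hold with $\varepsilon$
replaced by $C\alpha(\jp p)$ and $C\alpha(P)$. Moreover
$Z/z(\Lambda)$ and $g^2/\alpha(\Lambda)$ are $1+O(\alpha(\Lambda))$. For
$L\ge2$, $Ls\le\Lambda$, $\alpha=\alpha(s)$ and $b=1/(64\pi^3)$,
\begin{align}
\log\frac{\gamma(Ls)}{\gamma(s)}&=-b\alpha\,(\log L+O(1))+O_L(\alpha^2),\nonumber\\
\log\frac{z(Ls)}{z(s)}&=-\frac b3\alpha\,(\log L+O(1))+O_L(\alpha^2).\label{rg}
\end{align}
\end{prop}

\begin{proof}
The bounds on $\partial^d\Gamma$ are Lemma~\ref{marks}(a). An admissible
triple can be joined to the reference triple with $s=P$ as follows.
Remove the imaginary parts, move one of the two closest labels away from
the other two, and then move one label at a time. This takes $O(1)$
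segments of length $O(P)$, on which the largest momentum stays comparable
to $P$. The integral of $1/Q$ along them is bounded, because
$\int_0^Pt^{-2/5}dt\le CP^{3/5}$. Hence
$|\Gamma-\gamma(P)|\le C\alpha\gamma$.

By Lemma~\ref{marks}(b), $|\partial^3\Sigma|\le C\alpha z/s$ at
$\jp p=s$. So the Hessian of $\Sigma$ varies by $O(\alpha z)$ over momenta
of size comparable to $s$. Put $\sigma(s)=-\frac1{12}\Delta\Sigma(p_s)$.
Averaging over the hypercubic group gives
\[
-\partial_\mu\partial_\nu\Sigma(p')=2\sigma(s)\delta_{\mu\nu}
+O\big(\alpha(s)z(s)\max(s/\jp{p'},\jp{p'}/s)^{1/10}\big).
\]
The Laplacian of a periodic function has mean zero. Therefore
$\sigma(\Lambda)=O(\alpha z)$ and
$\sigma(s)=O(\alpha(s)z(s)(\Lambda/s)^{1/10})$. At $p'=0$, (\ref{norm})
gives $Z+\sigma(s)=1+O(\alpha(s)z(s)s^{1/10})$.

Now expand $\Sigma$ around $0$ to second order, and use
$\partial^d(p^2-\hat p^2)=O(a^2s^{4-d})$. For $\jp p=s$ and $d\le3$ this
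yields
\[
\partial^dW(p)=(Z+\sigma(s))\,\partial^dW_0(p)+O(\alpha z\,s^{2-d}).
\]
At $p_s$ we find $z(s)=Z+\sigma(s)+O(\alpha z)$. This proves the improved
(\ref{B1}) and the claim on $Z$. One artificial mark gives
$\gamma(\Lambda)=g_0+O(\alpha\gamma)$, hence the claim on $g$.

The improved bounds give $|sz'/z|+|s\gamma'/\gamma|\le C\alpha(s)$. For
leg momenta of size $s$, replace $G$ by $G_0/z(s)$ and $\Gamma$ by
$\gamma(s)$ in the triangle and in the first term of (\ref{ward}). The
errors are marked integrands with an extra factor $C\alpha(s)R^\kappa$.
By Lemma~\ref{marks}, $\partial\Gamma$ and $\partial^3\Sigma$ thus agree
with their free one-loop expressions up to $O_L(\alpha^2\gamma/s)$ and
$O_L(\alpha^2z/s)$. The one-loop integrals for $\gamma$ and $\sigma$ are
\begin{align*}
\int\frac{d^6k}{(2\pi)^6}\,G_0(k)G_0(k+p_s)G_0(k-p_s)&=b\log(\Lambda/s)+O(1),\\
\frac1{12}\int\frac{d^6k}{(2\pi)^6}\,\nabla G_0(k)\cdot\nabla G_0(k+p_s)
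&=\frac b3\log(\Lambda/s)+O(1).
\end{align*}
Integration from $s$ to $Ls$ gives (\ref{rg}).
\end{proof}

By (\ref{rg}),
$\alpha(Ls)^{-1}-\alpha(s)^{-1}=b\log L+O(1)+O_L(\alpha)$. Fix $L$ large
and then $\alpha_1$ small. This difference then lies in $[1,C]$, and
$z(Ls)\le z(s)$. Consequently every regular theory satisfies
\begin{equation}
\alpha\le2\lambda_r^2,\qquad Z\le Cz(s)\le C',\qquad
c\log\Lambda\le g^{-2}\le C(\lambda_r^{-2}+\log\Lambda).\label{af}
\end{equation}

\section{The continuum limit}\label{sec:lim}

\subsection{Convergence of the bare series}

\begin{prop}\label{tune}
For small $\lambda$ and $0<g<\lambda/2$ there is a subcritical $M^2$ at
which the theory is regular and $\lambda_r=\lambda$. The corresponding
spacing $a$ tends to $0$ as $g\to0$.
\end{prop}

\begin{proof}
For $M^2$ near $1$ the function $e^{0.85|x|}E^{-1}(0,x)$ is summable. So
the series converge for small $g$, with $W=W_0+O(g^2)$ and
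$\Gamma=g+O(g^3)$ together with three derivatives. Thus $M^2=1$ is
regular with $\lambda_r<\lambda$.

Decrease $M^2$ as long as it is subcritical and $\lambda_r<\lambda$, and
let $M_*^2$ be the infimum. The best constants in the definition of
regularity are continuous in $M^2$. Proposition~\ref{flow} and (\ref{af})
improve them to $C\lambda^2<\varepsilon$ and $2\lambda^2<\alpha_1$, and
slow variation keeps $z,\gamma$ positive. So the theory is regular on
$(M_*^2,1]$.

By (\ref{af}) and slow variation, $a$ and $Z$ decrease to positive
limits. In particular $M_*^2>0$. From now on freeze $a,Z$ at these limits.
The corresponding complex domains are contained in those used for
$M^2>M_*^2$. By monotone convergence the series converge at $M_*^2$. By
equicontinuity $G$ and $\Gamma$ converge uniformly as
$M^2\downarrow M_*^2$, and the bounds on their sizes persist.

We show that $M_*^2$ is subcritical. On the Banach space of continuous
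pairs $(G,\Gamma)$, with $G$ even and $\Gamma$ even and symmetric,
consider
\[
F(G,\Gamma;M^2)=\Big(\big[Z(\hat p^2+M^2/a^2)-\tilde\Sigma\big]^{-1},\ g_0+V\Big),
\qquad\tilde\Sigma=\int(2g_0-\Gamma+V)\,\Gamma D .
\]
The sums of the series are fixed points. By Lemma~\ref{marks} with an
artificial mark, $F$ is holomorphic near the fixed point at $M_*^2$.
There $V=\Gamma-g_0$ and $K$ is symmetric, so the variation of
$\tilde\Sigma$ under $(\delta G,\delta\Gamma)$ is exactly the right side
of (\ref{ward}). Use the equivalent norm
\[
\sup\jp p^3|\delta G/G|+\sup Q^3|\delta\Gamma|/\gamma(P).
\]
A variation of norm one acts as three marks on a single line or vertex.
By Lemma~\ref{marks}, the derivative of $F$ has norm at most
$C\alpha_1<1$.

The implicit function theorem now continues $(G,\Gamma)$ holomorphically
to a disc around $M_*^2$. At imaginary arguments these functions are
power series in $1-M^2$ with non-negative coefficients. By Pringsheim's
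theorem the series converge on the real diameter of the disc. So $M_*^2$
is subcritical, and it is regular by continuity. Its definition then
forces $\lambda_r=\lambda$. Finally $a\to0$ by (\ref{af}).
\end{proof}

\subsection{Uniqueness and Euclidean invariance}

\begin{prop}\label{comp}
Take two regular theories with the same small $\lambda_r=\lambda$, on
arbitrarily rotated lattices with spacings $\tilde a\le a$. For
$\jp p\le1/a$ and $P\le1/a$,
\[
\min(1,|\log(G/\tilde G)|)\le C(a\jp p)^\kappa,\qquad
\min(1,|\log(\Gamma/\tilde\Gamma)|)\le C(aP)^\kappa .
\]
\end{prop}

\begin{proof}
Let $\Theta\ge a^\kappa$ be the least number such that, in this range and
for $0\le d\le3$,
\[
\min\big(1,\jp p^d|\partial^d\log(G/\tilde G)|\big)\le\Theta\jp p^\kappa,\qquad
\min\big(1,Q^d|\partial^d\log(\Gamma/\tilde\Gamma)|\big)\le\Theta P^\kappa .
\]
Let $I$ be the integrand of a three-leg skeleton. Then
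$(\partial^dI)/\Gamma$ is $I/\Gamma$ times a polynomial in logarithmic
derivatives of the factors. Where $\nu\le1/a$, the two domains of
integration coincide. There we use
$|e^x-e^y|\le(|e^x|+|e^y|)\min(1,|x-y|)$. It bounds the difference of the
two integrands by $Cn\Theta\nu^\kappa$ times a sum of marked integrands,
each built from \emph{one} of the two theories. Where $\nu>1/a$, we bound
the two integrands separately and use $1\le\Theta\nu^\kappa$. The same
argument applies to (\ref{ward}). Lemma~\ref{marks} gives, for
$1\le d\le3$,
\[
\Big|\frac{\partial^d\Gamma}\Gamma-\frac{\partial^d\tilde\Gamma}{\tilde\Gamma}\Big|
\le C\lambda^2\Theta P^\kappa Q^{-d},\qquad
|G\partial^3\Sigma-\tilde G\partial^3\tilde\Sigma|\le C\lambda^2\Theta\jp p^{\kappa-3}.
\]

Put $\Theta'=\lambda^2\Theta+a^\kappa$. The first estimate controls the
derivatives of $\log(\Gamma/\tilde\Gamma)$. This function vanishes at
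$0$. Integrating along the reference ray and then along the path of
Proposition~\ref{flow}, we get the required bounds for $\Gamma$ with
$C\Theta'$ in place of $\Theta$. The path may leave the range only if $P$
is comparable to $1/a$, and then the bounds are trivial.

Next let $U=W-\tilde W$. We have
$|U|\le(|W|+|\tilde W|)\Theta\jp p^\kappa$,
$|\tilde G\partial^3\tilde\Sigma|\le C\lambda^2\jp p^{-3}$ and
$|Z\partial^3\hat p^2|\le Cza^2\jp p$. So the second estimate gives
$|\partial^3U|\le C\Theta'(z+\tilde z)\jp p^{\kappa-1}$. By (\ref{norm}),
$U$ and its first two derivatives vanish at $0$. Since $z,\tilde z$ vary
more slowly than $s^{\kappa/2}$, integration yields
\[
|\partial^dU|\le C\Theta'(z+\tilde z)\jp p^{\kappa+2-d},\qquad d\le3.
\]
Where $\Theta'\jp p^\kappa$ is small, this gives the required bounds for
$G$ with $C\Theta'$. Elsewhere they are trivial. Hence
$\Theta\le C(\lambda^2\Theta+a^\kappa)$, and so $\Theta\le Ca^\kappa$.
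\end{proof}

Thus $G$ and $\Gamma$ converge locally uniformly as $g\to0$. The limit
depends only on $\lambda$. It does not depend on the orientation of the
lattice, so it is $O(6)$-invariant. By Vitali's theorem $W$ converges for
$|\im p|<8/5$. All the bounds and (\ref{rg}) pass to the limit.

In the limit $\alpha(s)\to0$, so (\ref{rg}) can be used with arbitrarily
large $L$. This gives $\alpha(s)\sim1/(b\log s)$ and
$z(s)=(\log s)^{-1/3+o(1)}$, the asymptotics in Theorem~\ref{main}(iii).

\subsection{$N$-point functions}

Distribute the factors $z$ over the vertices as in Lemma~\ref{marks}.
Lemma~\ref{pc}(a) and (\ref{af}) give
\begin{equation}
|\Gamma|\le C\lambda,\qquad|\Gamma_N|\le(C\lambda)^N\quad(N\ge4)\label{GN}
\end{equation}
for all admissible labels. The factor $\nu$ in that lemma makes the tails
of the integrals uniformly small, so $\Gamma_N$ converges as $g\to0$.

The function $S^c_N$ is a sum over at most $C^N$ planar trees, with lines
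$G$ and vertices $\Gamma,\Gamma_4,\Gamma_5,\dots$. For labels with
$|\im u_i|\le2/5$, its Fourier transform is therefore bounded by
$C^N\lambda^{N-2}$. It follows that every series (\ref{tau}) converges at
the $M^2$ of Proposition~\ref{tune}. It also follows that the smeared
functions converge, to Euclidean invariant limits with
\begin{equation}
|S_N(f_1\otimes\dots\otimes f_N)|\le C^N\prod\nolimits_i|f_i|\label{growth}
\end{equation}
for a fixed Schwartz norm. Finally, shift the labels on two complementary
arcs of the boundary in opposite imaginary directions. This shows that
$S^c_N$, smeared with compactly supported test functions, decays at
least like $e^{-3t/4}$ in the distance $t$ between any two arguments.

\section{Reflection positivity}\label{sec:rp}

\subsection{Convergence implies positivity}

\begin{thm}\label{rp}
Let $g,M^2>0$ be such that all series (\ref{tau}) converge. Then
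$\tau(A^*A)\ge0$ for every polynomial $A$. If $A$ involves only sites
with $x_0>0$, then $\tau((\theta A)^*A)\ge0$.
\end{thm}

\begin{proof}
We use free stochastic calculus \cite{BS} on the full Fock space over an
$L^2$-space, with vacuum $\Omega_0$ and vacuum trace $\tr$. A finite sum
$Y$ of multiple Wigner integrals is a bounded operator, determined by the
vector $Y\Omega_0$. At fixed degree the norms $\|Y\|$ and $\|Y\Omega_0\|$
are equivalent. Let $\mathcal P$ be the cone of those $Y$ for which the
kernels $Y\Omega_0$ are non-negative. The product of two Wigner integrals
is a sum of contractions with coefficient one. So $\mathcal P$ is closed
under sums and products. It is also closed under $Y\mapsto Y-\tr Y$.

Let $U\subset\Z^6$. For $x\notin U$, let $B(x)$ be formal power series in
$g$ with joint law $\tau$. Assume that their coefficients are
self-adjoint elements of $\mathcal P$, with norm and degree bounded in
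$x$. Let $E_U$ be the restriction of $E$ to $U$, and put
$\bar B(x)=\sum_{y\notin U,\,|y-x|=1}B(y)$. Take new two-sided free
Brownian motions $X_t(x)$, $x\in U$. Define $\Psi_t=B$ outside $U$, and
on $U$
\begin{equation}
\Psi_t=\int_{-\infty}^te^{-(t-s)E_U}\Big(\sqrt2\,dX_s+
\big[\bar B+g(\Psi_s^2-\tr\Psi_s^2)\big]ds\Big).\label{langevin}
\end{equation}
The semigroup has non-negative entries and norm at most $e^{-tM^2}$ on
$\ell^\infty$. So (\ref{langevin}) determines, order by order, a
stationary process whose coefficients have the same properties as those
of $B$.

We claim that the law $\tau'$ of $\Psi_0$ equals $\tau$ as a formal power
series. Apply the free It\^o formula to a word and use stationarity. The
result is the sum, over the letters of the word that lie in $U$, of the
equations (\ref{SD}) for $\tau'$, where $A$ is the cyclic remainder of
the word. The functional $\tau$ satisfies the same summed equations.

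These equations have only one solution with bounded coefficients and
given values on words outside $U$. Indeed, for a word with $k\ge1$
letters in $U$, the equation expresses $\sum_{i=1}^kE_U^{(i)}$ applied to
the unknown function through three kinds of terms: lower orders in $g$,
shorter words, and words of the same length with fewer letters in $U$.
This operator is invertible on $\ell^\infty(U^k)$. Induction proves the
claim.

For a word $A$ write $A(\Psi_0)\Omega_0=\sum_kg^k\xi_k$, where
$\xi_k\ge0$. By the claim,
\[
\sum_{k,l}g^{k+l}\langle\xi_k,\xi_l\rangle=\tau(A^*A)<\infty .
\]
All terms are non-negative, so the series converges in norm to a vector
$\xi(A)$. Extending linearly, we have
$\tau(A^*A')=\langle\xi(A),\xi(A')\rangle$. The choice $U=\Z^6$ proves
the first assertion.

Now let $B$ be the restriction of this first solution to the plane
$x_0=0$, and repeat the construction with $U=\{x_0\ne0\}$. The noise
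space is $\mathfrak h_0\oplus\mathfrak h_+\oplus\mathfrak h_-$. Here
$\mathfrak h_0$ carries $B$, and $\mathfrak h_\pm$ carry the new noises
in the two half-spaces. Equation (\ref{langevin}) does not couple the
half-spaces. If $A$ is supported in $x_0>0$, then $\xi(A)$ lies in the
Fock space over $\mathfrak h_0\oplus\mathfrak h_+$, and $\xi(\theta A)$
is its image under the exchange of $\mathfrak h_+$ and $\mathfrak h_-$.
Let $\Pi$ project onto the Fock space over $\mathfrak h_0$. Then
\[
\tau((\theta A)^*A)=\langle\xi(\theta A),\xi(A)\rangle=\|\Pi\xi(A)\|^2\ge0.
\qedhere
\]
\end{proof}

Both inequalities pass to the continuum limit, which we also denote by
$\tau$. For a positive trace, (\ref{growth}) implies that $\Phi(f)$ acts
in the GNS representation with norm at most $C|f|$. This proves
Theorem~\ref{main}(i).

\subsection{Wightman functions}

Let $\mathcal H$ be the Hilbert space of the form $\tau((\theta A)^*A')$.
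Write $[A]$ for the class of $A$, put $\Omega=[1]$, and let $H$ and
$\vec{\mathbf P}$ be energy and momentum. The decay of the connected
functions gives $H\ge3/4$ on $\Omega^\perp$. For
$\epsilon_i\in\{\sL,\sR\}$ define
\begin{equation}
S^\epsilon(x_1,\dots,x_N)=\tau\Big(\prod_{\epsilon_i=\sL}^{\longrightarrow}\Phi(x_i)
\prod_{\epsilon_i=\sR}^{\longleftarrow}\Phi(x_i)\Big),\label{LR}
\end{equation}
where the arrows indicate increasing and decreasing $i$. By cyclicity of
$\tau$, the Osterwalder--Schrader form of this two-component family is a
restriction of the scalar product of $\mathcal H$.

We use the reconstruction theorem \cite{OS} in the following form.
Euclidean invariant, reflection positive functions obeying (\ref{growth})
are, at time-ordered points, the Fourier--Laplace transforms of tempered
Wightman distributions. These are positive, Poincar\'e invariant and
satisfy the spectrum condition. Permutation symmetry is used in \cite{OS}
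only to prove locality. We obtain $\varphi_\sL,\varphi_\sR$ on a subspace
of $\mathcal H$, and they agree on $\Omega$.

The function (\ref{LR}) is unchanged if neighbouring arguments $j,j+1$ of
different type are exchanged. Let $\mathcal W,\mathcal W'$ be the
Wightman functions for the two orders. Consider the connected set
$\mathcal O$ of configurations in which $z_{j+1}-z_j$ is real and
spacelike, while all other successive differences lie in the forward
tube. A small complex boost moves a point of $\mathcal O$ into the tube
of either order. By the Bargmann--Hall--Wightman theorem \cite{SW}, both
functions are holomorphic near $\mathcal O$.

Near a Euclidean point of $\mathcal O$, small rotations produce either
time order. So both functions equal $S^\epsilon$ on a Euclidean
neighbourhood of that point. They therefore agree on a complex
neighbourhood, and hence on $\mathcal O$. Taking boundary values gives
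$[\varphi_\sL(x),\varphi_\sR(y)]=0$ for spacelike $x-y$. This proves
Theorem~\ref{main}(ii).

\subsection{The mass shell}

By $O(6)$-invariance, $W(p)=W(\zeta e)$ with $\zeta^2=p^2$, and
$|\im\zeta|\le|\im p|$. On $|\im p|<8/5$ we know that
$W=z(\jp p)(1+p^2+O(\lambda^2\jp p^2))$ and
$|\log z(s)|\le C\lambda^2\log s$. By Rouch\'e's theorem $W(\zeta e)$ has
exactly two zeros in the strip. They are simple, and by symmetry they are
$\pm\ii m$ with real $m=1+O(\lambda^2)$. Thus $(p^2+m^2)G(p)$ is
holomorphic in the strip. With the maximum principle near the zeros, and
with Proposition~\ref{flow}, we get
\begin{equation}
(p^2+m^2)G(p)=1+O(\lambda^2\jp p)\quad(|\im p|\le\tfrac32),\qquad
\Gamma=\lambda+O(\lambda^3P).\label{pert}
\end{equation}
After its pole term is subtracted, the two-point function decays at every
rate below $8/5$. So the K\"all\'en--Lehmann measure is an atom of weight
$1+O(\lambda^2)$ at the mass $m$, plus a measure on masses $\ge8/5$. This
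completes Theorem~\ref{main}(iii).

\section{Scattering}\label{sec:scat}

\subsection{Haag--Ruelle states}

In this section $k^2$ is the Minkowski square,
$\omega=(m^2+\vec k^2)^{1/2}$, and
$e_x(k)=e^{-k_0x_0-\ii\vec k\cdot\vec x}$ for Euclidean $x$. We write
$\varphi(f)=\int f(k)\hat\varphi(k)dk$, where $\hat\varphi(k)$ adds the
momentum $k$. The reconstruction gives
\begin{equation}
[\Phi(x)\Phi(y)]=\iint e_x(k)e_y(k')\times
\begin{cases}\hat\varphi_\sL(k)\hat\varphi(k')\Omega,&0<x_0<y_0,\\
\hat\varphi_\sR(k')\hat\varphi(k)\Omega,&0<y_0<x_0.\end{cases}\label{laplace}
\end{equation}

Let $f_1,f_2$ be test functions with small supports near the mass shell
and disjoint velocity supports. Put $f_{i,t}=e^{\ii t(k_0-\omega)}f_i$,
$B_1=\varphi_\sL(f_{1,t})$, $B_2=\varphi_\sR(f_{2,t})$ and
$\Psi(t)=B_1B_2\Omega$. The standard argument \cite{Hepp}, in the form
used for wedge-local fields \cite{Duell}, applies. The shell is isolated,
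so $\dot B_i\Omega=0$ and $\dot\Psi=[\dot B_1,B_2]\Omega$. The two wave
packets separate linearly in $t$. By Theorem~\ref{main}(ii), commutators
between them are $O(|t|^{-\infty})$. Hence the limits
$\Psi^\pm=\Psi(\pm\infty)$ exist. The mass gap gives
$B_1^*B_1\Omega=\|B_1\Omega\|^2\Omega$, so
\[
\|\Psi^+\|=\|\Psi^-\|=\|\varphi(f_1)\Omega\|\,\|\varphi(f_2)\Omega\| .
\]

We now specialise. Let $\rho\ge0$ be a radial test function on $\R^6$,
supported in $|x|\le1/4$, with integral one. Put
$\hat\rho(k)=\int\rho(x)e_x(k)dx$, which is a positive constant on the
mass shell. Let $\psi_1,\psi_2\ge0$ be non-zero test functions supported
in disjoint closed balls in $|\vec k|\le1/10$. Let $\chi$ be a test
function supported in $[-0.01,0.01]$ with $\chi(0)=1$. Take
\[
f_i(k)=\psi_i(\vec k)\,(k_0+\omega)\,\hat\rho(k)\,\chi(k_0-\omega).
\]
For small $\lambda$ we have $0.99\le\omega\le1.02$ on these supports.

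\begin{thm}\label{S}
For these wave packets,
$\liminf_{\lambda\to0}\lambda^{-2}\|\Psi^+-\Psi^-\|>0$.
\end{thm}

This proves Theorem~\ref{main}(iv). As in two dimensions \cite{OSen,EEF},
we identify the leading order of the amplitude. Euclidean perturbation
theory does not by itself control real times. We therefore first express
$\Psi^+-\Psi^-$ through Euclidean vectors of norm $O(\lambda^2)$. The
integration over Euclidean relative time is familiar from \cite{Lue}.

\subsection{A Euclidean reduction formula}

Put $\Phi_\rho(x)=\Phi(\rho(\cdot-x))$ and $J=(m^2-\Delta)\Phi_\rho$. Let
$h=h_0(H)h_1(\vec{\mathbf P})$ be a smooth real cutoff. We take it
supported in $1.9\le H\le2.1$, $|\vec{\mathbf P}|\le1/4$, and equal to
one for $1.95\le H\le2.05$, $|\vec{\mathbf P}|\le1/5$. With $e_0$ the
time direction, define
\[
v(x,y)=h\,e^{sH}[J(x+se_0)J(y+se_0)],
\]
which is independent of $s$ for large $s$.

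\begin{lem}\label{vb}
For $x_0=0$ and every $N$, uniformly in small $\lambda$,
\[
\|v(x,y)\|\le C_N\lambda^2(1+|\vec x-\vec y|)^{-N}\times
\begin{cases}e^{-1.4y_0},&y_0\ge0,\\ e^{0.7|y_0|},&y_0\le0.\end{cases}
\]
\end{lem}

\begin{proof}
Let $t=|y_0|$, and shift both points so that the earlier one has time
$1$. Let $\mathcal D=m^2-H^2+\vec{\mathbf P}^2$. It acts on $[J(x)J(y)]$
as $m^2-\Delta$ in the common translation of $x$ and $y$. Let $w$ be the
component of $\mathcal D[J(x)J(y)]$ orthogonal to $\Omega$. Since
$\mathcal D$ is invertible on the support of $h$,
\begin{equation}
v=h\,\mathcal D^{-1}e^{sH}w,\qquad s=1+\max(-y_0,0).\label{vw}
\end{equation}
It suffices to prove
$\|h_0(H)w\|^2\le C_N\lambda^4e^{-2.8t}(1+|\vec x-\vec y|)^{-N}$.

For $u\ge0$, $\langle w,e^{-uH}w\rangle$ is a four-point function at the
points $\theta y,\theta x,x+ue_0,y+ue_0$, in this cyclic order. The
vacuum term has been removed, so two terms remain.

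The first is the pairing $(14)(23)$. It is the Laplace transform of a
positive measure $\varrho_0$ supported on energies $\ge16/5$, because $J$
creates no one-particle states. By (\ref{pert}), $(p^2+m^2)^2G$ is a
polynomial plus $O(\lambda^2\jp p^3)$ for $|\im p|\le3/2$. The polynomial
does not contribute across the plane $x_0=0$. A shift of contour shows
that $\varrho_0$ has total mass at most $C\lambda^4e^{-2.8t}$.

The second is the connected term. Write $p_{ij}=p_i+p_j$. Its Fourier
transform, without the factors from $\rho$, is
\[
(p_{12}^2+m^2)^2\prod_{i=1}^4(p_i^2+m^2)G(p_i)\,
\big[\Gamma\,G(p_{12})\,\Gamma+\Gamma\,G(p_{23})\,\Gamma+\Gamma_4\big].
\]
For labels with $|\im u_i|\le3/4$ and $|\im p_{23}|\le4/5$, this is
holomorphic. By (\ref{GN}) and (\ref{pert}) it equals
\[
\lambda^2(p_{12}^2+m^2)+\lambda^2(p_{12}^2+m^2)^2G(p_{23})
\]
up to $\lambda^4$ times a polynomially bounded function. In position
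space the two explicit terms are supported where the second and third
points coincide. They do not contribute, since these points lie on
opposite sides of the plane.

In the remainder, shift the label between the two points farthest from
the plane by $\pm0.7\,\ii e_0$, and the other labels by
$\mp0.7\,\ii e_0$. Shift the label between the first two points by a
further $0.05\,\ii$ in the direction of $\pm(\vec x-\vec y)$. With the
appropriate signs, the connected term is at most
$C\lambda^4e^{-2.8t}e^{-|\vec x-\vec y|/20}$ for all $u\ge0$.

Let $\varrho$ be the spectral measure of $H$ in the vector $w$. We have
shown that $\varrho-\varrho_0$ has total variation at most
$C\lambda^4e^{-2.8t}$, and that its moments in the variable $e^{-H}$ obey
the last bound. Also $\|h_0(H)w\|^2=\int h_0^2\,d(\varrho-\varrho_0)$. By
Jackson's theorem, $h_0^2$ is within $C_Nn^{-N}$ of a polynomial of
degree $n$ in $e^{-H}\in[0,1]$. The absolute values of its coefficients
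sum to at most $C^n$. Taking $n$ to be a small multiple of
$1+|\vec x-\vec y|$ proves the claim.
\end{proof}

Let
$F_{i,t}(y)=(2\pi)^{-5}\int\psi_i(\vec k)e^{-\ii t\omega}
e^{\omega y_0+\ii\vec k\cdot\vec y}d\vec k$. These functions are
annihilated by $m^2-\Delta$.

\begin{lem}\label{red}
We have
\begin{equation}
\Psi^+-\Psi^-=-\ii\int dt\int d\vec x\int dy\;
F_{1,t}(0,\vec x)\,F_{2,t}(y)\,e^{\ii tH}v((0,\vec x),y).\label{reduction}
\end{equation}
The norm of the integrand is at most $\lambda^2$ times an integrable
function independent of $\lambda$.
\end{lem}

\begin{proof}
By non-stationary phase, $F_{1,t}$ and $F_{2,t}$ decay rapidly outside
$t$ times two fixed disjoint sets of velocities. The constants for
$F_{2,t}$ are polynomials in $|y_0|$ times $e^{1.02y_0}$ for $y_0>0$, and
times $e^{-0.99|y_0|}$ for $y_0<0$. Lemma~\ref{vb} now gives the
majorant.

Write $v=(m^2-\Delta_y)v'$, where $v'$ is defined like $v$ with
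$\Phi_\rho(y)$ in place of $J(y)$. Apply Green's identity in $y$, and use
(\ref{laplace}) for the boundary terms. The cutoff $h$ confines $k+k'$ to
a compact set.

As $y_0\to-\infty$, the vector $(m^2-k^2)\hat\varphi(k)\Omega$ has
$k_0\ge8/5$, so $k_0'\le1/2$. Then $v'=O(e^{0.6|y_0|})$, and the boundary
term vanishes. As $y_0\to+\infty$, the continuous spectrum in $k'$ gives
$O(e^{-1.5y_0})$ and drops out. The mass shell gives the Wronskian
$2\omega$, which is the factor $k_0+\omega$ in $f_2$.

Hence the integral over $\vec x$ and $y$ in (\ref{reduction}) equals
\[
Y(t)=h\int\psi_1(\vec k)\,e^{\ii t(k_0-\omega)}(m^2-k^2)\hat\rho(k)\,
\hat\varphi_\sL(k)\,dk\ \varphi(f_2)\Omega .
\]
The derivative $\dot\Psi(t)$ is $-\ii$ times the same expression with the
extra factor $\chi(k_0-\omega)$, and $h=1$ on its spectral support. This
factor amounts to convolving $Y$ in $t$ with a function of integral
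$\chi(0)=1$. Integration over $t$ gives (\ref{reduction}).
\end{proof}

\subsection{The leading amplitude}

\begin{proof}[Proof of Theorem~\ref{S}]
Let $\xi=[\Phi(g_1)\Phi(g_2)]$, where the test functions $g_i$ have
compact support at positive times. Its norm is bounded in $\lambda$.
Consider $\langle\xi,e^{-uH-\ii\vec c\cdot\vec{\mathbf P}}w\rangle$, with
$w$ as in Lemma~\ref{vb}. By (\ref{GN}) and (\ref{pert}), the pairing
term and $\Gamma_4$ contribute $O(\lambda^4)$, and the two tree graphs
remain.

After division by $\lambda^2$, the limit is the corresponding matrix
element in the free unsymmetrised two-particle space of mass $1$. There
$\xi$ is replaced by $\xi_0=[g_1]\otimes[g_2]$, and $w$ by
\[
w_0=\iint dz\,dz'\,\rho(z-x)\rho(z'-y)
\big[\delta(z-z')+(1-\Delta)^{-1}(z,z')\,\mathcal D\big]\,e_z\otimes e_{z'} .
\]
The proof of Lemma~\ref{vb} shows that $\|w\|\le C\lambda^2$. So the
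joint spectral measures of $(H,\vec{\mathbf P})$ between $\xi$ and
$\lambda^{-2}w$ have bounded total variation, and their
Fourier--Laplace transforms converge. By the Stone--Weierstrass theorem,
their integrals against continuous compactly supported functions converge
too. We may therefore pass to the limit in (\ref{vw}), and then in
(\ref{reduction}) by dominated convergence. Thus
$\lambda^{-2}\langle\xi,\Psi^+-\Psi^-\rangle$ tends to
$\langle\xi_0,\Xi\rangle$, where $\Xi$ is the right side of
(\ref{reduction}) computed from $w_0$.

We evaluate $\Xi$ at on-shell momenta $l_1,l_2$. The $y$-integral
replaces $\rho(z'-y)$ by a superposition of $\hat\rho(k_2)e_{z'}(-k_2)$.
The $z'$-integral of the propagator then gives $1/(1-(l_2-k_2)^2)$. The
integrals over $\vec x$ and $t$ give conservation of momentum and energy.
Up to a non-zero constant,
\[
\Xi(l_1,l_2)=\iint d\vec k_1d\vec k_2\,\psi_1(\vec k_1)\psi_2(\vec k_2)\,
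\delta^6(l_1+l_2-k_1-k_2)
\Big[\frac1{1-(k_1+k_2)^2}+\frac1{1-(l_2-k_2)^2}\Big].
\]
On the support, $4\le(k_1+k_2)^2\le4.04$ and $-0.04\le(l_2-k_2)^2\le0$.
The bracket therefore exceeds $0.6$. Since $\psi_i\ge0$, we have
$\Xi\ne0$. The vectors $\xi_0$ are total, so
$\langle\xi_0,\Xi\rangle\ne0$ for some choice of $g_1,g_2$.
\end{proof}

\section{Summary and outlook}

The planar $\Phi^3_6$ model has an asymptotically free continuum limit at
small coupling, and this limit is a relativistic quantum theory with a
positive metric. Its mass shell is sharp and its particles scatter, with
the planar tree amplitude as the leading term. The link between the
Euclidean construction and unitarity is Theorem~\ref{rp}, which needs no
smallness assumption beyond convergence of the bare series.

Three problems remain open here. Our estimates isolate the amplitude of
order $\lambda^2$, but not the production amplitude of order $\lambda^3$
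that one expects from Aks' theorem \cite{Aks}. We have not addressed
asymptotic completeness. Finally, Proposition~\ref{tune} stops at small
$\lambda$, and the continuum theory at the boundary of convergence is not
known.

\end{document}
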